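\documentclass[a4paper,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\DeclareMathOperator{\tsp}{tsp}
\DeclareMathOperator{\mst}{mst}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sign}{sign}
\newcommand{\Ts}{\mathsf{Ts}}
\newcommand{\La}{\mathsf{La}}
\newcommand{\LF}{\mathsf{LF}}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\1}{\mathbf 1}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{A characterization of the lamplighter metrics that embed into $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the lamplighter graph over a connected graph embeds bi-Lipschitzly into $L_1$ if and only if the cost of Steiner trees in the graph is comparable to a hypergraph cut function. As a consequence, for a finitely generated amenable group $\Gamma$, the group $\bZ_2\wr\Gamma$ embeds into $L_1$ if and only if $\Gamma$ is virtually cyclic. The same method shows that the $L_1$-distortion of $\bZ_2\wr\bZ_n^m$ is of order $m\log n$ for all $m,n\geq2$, which answers a question of Antonelli, Caputo, Cavallucci, Nalon, Naor and Wald. On the positive side, we construct a graph of maximal degree $3$ whose lamplighter graph embeds into $L_1$, although the graph has no stochastic embedding into trees. Finally, embeddability into $L_1$ passes from the Lipschitz free space to the lamplighter space, but not conversely.
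\end{abstract}

\maketitle

\section{Introduction}

Distances in the lamplighter group $\bZ_2\wr\Gamma$ are lengths of optimal travelling salesman paths in $\Gamma$. An embedding of this group into $L_1$ is therefore a way to estimate all those lengths at once by cuts. This makes the existence of such an embedding a natural question both in geometric group theory and in the theory of algorithms. The question makes sense with any graph, or any metric space, in place of $\Gamma$.

Embeddings were constructed for cyclic groups by Naor and Peres \cite{NP08}, for free groups by de Cornulier, Stalder and Valette \cite{CSV12}, and for trees in \cite{BMSZ21}. Baudier, Motakis, Schlumprecht and Zs\'ak \cite{BMSZ22} then found a general sufficient condition: it is enough that the ground space embed stochastically into dominating tree-metrics. By a theorem of Gartland \cite{Gar25}, this covers all hyperbolic groups. In the other direction, Naor and Peres \cite{NP11} asked whether $\bZ_2\wr\bZ^2$ embeds into $L_1$. Antonelli, Caputo, Cavallucci, Nalon, Naor and Wald \cite{A+26} recently proved that it is not even bi-Lipschitz equivalent to a metric of negative type. Their Poincar\'e inequality is built on the axis-parallel lines of the grid, and they point out that it yields further examples. Gartland, Randrianantoanina and Randrianarivony \cite{GRR26} characterized the lamplighter spaces that embed into Hilbert space. To our knowledge no characterization was available for $L_1$.

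We give one here. Let $\sigma(X)$ be the least distortion with which the cost of a minimum spanning tree on a finite set $A\subset X$ can be represented as the measure of the cuts that split $A$. Up to a factor $2$, this is the $\ell_1$-distortion of the Steiner diversity of $X$, introduced by Bryant and Tupper \cite{BT14}. We prove that every connected graph $G$ satisfies
\[
\sqrt{\sigma(G)}\lesssim c_1(\La(G))\lesssim\sigma(G),
\]
and that the same holds for the travelling salesman semi-metric over any metric space (Theorem~\ref{thm:main}). The point is the lower bound. A cut of the lamplighter graph is an arbitrary family of Boolean functions of the lamps, and we have to extract cuts of the ground space from it. This is done with a strengthening of Talagrand's isoperimetric inequality on the discrete cube.

The characterization is effective in both directions. On the negative side, it settles the problem for every amenable base group. If $\Gamma$ is amenable and $H$ is non-trivial, both finitely generated, then $H\wr\Gamma$ embeds into $L_1$ if and only if $H$ does and $\Gamma$ is virtually cyclic (Theorem~\ref{thm:amenable}). This includes base groups of exponential growth, such as $\bZ_2\wr\bZ$ and the solvable Baumslag--Solitar groups. We also show that the $L_1$-distortion of $\bZ_2\wr\bZ_n^m$ is of order $m\log n$ (Theorem~\ref{thm:tori}), as asked in \cite{A+26}.

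On the positive side, it produces embeddings that random trees cannot provide. We construct a connected graph $G$ of maximal degree $3$ such that $\La(G)$ embeds into $L_1$, while $G$ has no stochastic embedding into trees (Theorem~\ref{thm:example}). Thus the converse of the main result of \cite{BMSZ22} is false. In fact the Lipschitz free space over $G$ does not embed into $L_1$. So the parallel between lamplighter metrics and the Earthmover distance, which guided both \cite{BMSZ22} and \cite{A+26}, is not an equivalence. One implication does survive (Corollary~\ref{cor:free}).

Section~\ref{sec:steiner} introduces $\sigma$, and Section~\ref{sec:crossing} contains the proof of the characterization. The lower bounds are in Section~\ref{sec:app}, the graph $G$ is built in Section~\ref{sec:example}, and Section~\ref{sec:free} deals with free spaces.

\section{Lamplighter metrics and the Steiner distortion}\label{sec:steiner}

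We use the notation of \cite{BMSZ22}. Let $(X,d)$ be a metric space with at least two points. For a finite $C\subset X$, let $\tsp(x,C,y)$ be the least length of a finite sequence from $x$ to $y$ that visits every point of $C$. On the pairs $(A,x)$, with $A\subset X$ finite and $x\in X$, put
\[
\tau((A,x),(B,y))=\tsp(x,A\triangle B,y),\qquad d_{\La}((A,x),(B,y))=\tau((A,x),(B,y))+|A\triangle B|.
\]
These define the semi-metric space $\Ts(X)$ and the metric space $\La(X)$. If $X$ is a connected graph then $\La(X)$ is its lamplighter graph, and if $X$ is a Cayley graph of $\Gamma$ then $\La(X)$ is a Cayley graph of $\bZ_2\wr\Gamma$.

We write $c_1(M)$ for the infimal distortion of an embedding of $M$ into a space $L_1(\mu)$, and $\lesssim$ for inequality up to a universal constant. Two standard facts will be used (see \cite{Ost13}). First, $c_1(M)$ is the supremum of $c_1$ over the finite subsets of $M$. Second, if $M$ is finite and $f\colon M\to L_1$, then there are weights $\lambda(\phi)\geq0$, indexed by the functions $\phi\colon M\to\{0,1\}$, such that
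\begin{equation}\label{eq:cutcone}
\|f(u)-f(v)\|_1=\sum_\phi\lambda(\phi)\,|\phi(u)-\phi(v)|\qquad(u,v\in M).
\end{equation}

\begin{lem}\label{lem:ts}
If $G$ is a connected graph then $c_1(\La(G))\leq c_1(\Ts(G))\leq3c_1(\La(G))$.
\end{lem}

\begin{proof}
For the first inequality add the coordinate $\1_A$, as in \cite[Lemma 2]{BMSZ22}. For the second consider the map $(A,x)\mapsto(A\setminus\{x\},x)$. It preserves $\tau$ and identifies pairs with $\tau=0$. If $\tau\geq1$, the lamp sets of the two images differ in at most $\tau+1\leq2\tau$ points. So the map embeds $\Ts(G)$ into $\La(G)$ with distortion at most $3$.
\end{proof}

For a finite $A\subset X$ let $\mst(A)$ be the length of a minimum spanning tree on $A$, with $\mst(\emptyset)=0$. Doubling a tree and taking shortcuts shows that
\begin{equation}\label{eq:mst}
\mst(C)\leq\tsp(x,C,y)\leq2\mst(C)\qquad\text{whenever }x,y\in C.
\end{equation}
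A set $S$ \emph{splits} $A$ if both $A\cap S$ and $A\setminus S$ are non-empty. A \emph{cut measure} on a finite set $X$ is a finite positive measure $w$ on the family of its subsets. We put $\delta_w(A)=w\{S: S\text{ splits }A\}$.

\begin{defn}
The \emph{Steiner distortion} $\sigma(X)$ of a finite metric space is the least $D$ for which there is a cut measure $w$ with
\begin{align}
\delta_w(\{x,y\})&\leq D\,d(x,y)&&(x,y\in X),\label{eq:upper}\\
\delta_w(A)&\geq\mst(A)&&(A\subset X).\label{eq:lower}
\end{align}
For infinite $X$, we let $\sigma(X)$ be the supremum of $\sigma(Y)$ over the finite $Y\subset X$.
\end{defn}

A set that splits $A$ splits an edge of every spanning tree on $A$. Hence \eqref{eq:upper} implies $\delta_w(A)\leq D\mst(A)$. Note also that $\sigma$ does not increase on passing to subsets. The next embedding is the wall construction of \cite{CSV12}.

\begin{lem}\label{lem:embed}
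$c_1(\Ts(X))\leq2\sigma(X)$.
\end{lem}

\begin{proof}
We may assume that $X$ is finite. Let $w$ witness $\sigma(X)$. For $S\subset X$, let $S_x$ be whichever of $S$ and $X\setminus S$ does not contain $x$. Define
\[
f(A,x)=\sum_{S}w(\{S\})\,e_{(S,\,S_x,\,A\cap S_x)},
\]
where the $e$'s are distinct unit vectors of $\ell_1$. Let $C=(A\triangle B)\cup\{x,y\}$. The terms of $f(A,x)$ and $f(B,y)$ indexed by $S$ coincide exactly when $S$ does not split $C$. So $\|f(A,x)-f(B,y)\|_1=2\delta_w(C)$. By \eqref{eq:mst} this lies between $\tau$ and $2\sigma(X)\tau$.
\end{proof}

Recall that a \emph{stochastic $D$-embedding} of $X$ is a random non-contracting map $f$ into a random metric space such that $\bE\,d(f(x),f(y))\leq Dd(x,y)$ for all $x,y$.

\begin{lem}\label{lem:permanence}
Let $X$ be a finite metric space.
\begin{enumerate}
\item[(a)] If $X$ stochastically $D$-embeds into spaces with $\sigma\leq K$, then $\sigma(X)\leq DK$.
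\item[(b)] Suppose that $X$ is obtained from spaces $X_1,\dots,X_r$ by attaching each one to the union of the previous ones at a single point, distances being added through the points of attachment. Then $\sigma(X)\leq2\max_i\sigma(X_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), pull the cut measures back to $X$ and average them. For (b), let $\pi_i\colon X\to X_i$ be the nearest point map, so that $d(x,y)=\sum_id(\pi_ix,\pi_iy)$. The sum $w$ of the pulled back cut measures satisfies \eqref{eq:upper} with $D=\max_i\sigma(X_i)$, and $\delta_w(A)\geq\sum_i\mst(\pi_iA)$. The union of spanning trees on the sets $\pi_iA$ connects any two points of $A$, so its length is at least $\frac12\mst(A)$. Now use $2w$.
\end{proof}

In particular tree-metrics have $\sigma\leq2$. Lemmas~\ref{lem:embed} and~\ref{lem:permanence} therefore contain the criterion of \cite[Corollary 7]{BMSZ22}. The bound on $\sigma$ by random trees is due to Bryant and Tupper \cite{BT14}.

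\section{A crossing lemma for travelling salesman semi-metrics}\label{sec:crossing}

We begin with an inequality for Boolean functions. It contains Talagrand's bound \cite{Tal93} on the variance of $\phi_0$ by the expected square root of its sensitivity. To see this, let $\phi_i$ be $\phi_0$ with the $i$th bit frozen. What we need is to count changes along the sequence $(\phi_i)$, rather than indices with $\phi_i\neq\phi_0$. The proof uses martingale jump counting in the spirit of \cite{Lep76,PX88}.

\begin{lem}\label{lem:boolean}
Let $\phi_0,\dots,\phi_n$, $n\geq1$, be $\{0,1\}$-valued functions of independent uniform bits $\omega_0,\dots,\omega_n$, such that $\phi_i$ does not depend on $\omega_i$. Let $N=\sum_{i=1}^n|\phi_i-\phi_{i-1}|$. Then
\[
\Var(\phi_0)\leq22\,\bE\sqrt N.
\]
\end{lem}

\begin{proof}
Put $v=\Var(\phi_0)$, $g_i=\bE[\phi_0\mid\omega_1,\dots,\omega_i]$ and $\Delta_i=g_i-g_{i-1}$. Thus $g_0=\bE\phi_0$ and $g_n=\phi_0$. For each $k\geq1$ define a lazy copy of this martingale by $g^k_0=g_0$ and
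\[
g^k_i=\begin{cases}g_i&\text{if }|g_i-g^k_{i-1}|\geq2^{-k},\\ g^k_{i-1}&\text{otherwise.}\end{cases}
\]
Then $|g_i-g_i^k|<2^{-k}$ for all $i$. Let
\[
Q_i=\sum_{j\leq i}\Delta_j^2,\qquad M^k_i=\sum_{j\leq i}(g_{j-1}-g^k_{j-1})\Delta_j,\qquad R_i=Q_i+\sum_{k\geq1}(M^k_i)^2.
\]
One of $g_j^k-g^k_{j-1}$ and $g_j-g^k_j$ always vanishes, so
\[
(g_j^k-g^k_{j-1})^2+(g_j-g_j^k)^2=(g_j-g^k_{j-1})^2=(g_{j-1}-g^k_{j-1}+\Delta_j)^2.
\]
Expanding the last square and summing over $j\leq i$ gives
\begin{equation}\label{eq:lazy}
\sum_{j\leq i}(g^k_j-g^k_{j-1})^2\leq Q_i+2M_i^k\leq R_i+1.
\end{equation}

Each $M^k$ is a martingale with $\bE(M^k_n)^2\leq4^{-k}v$. So $R$ is a non-negative submartingale with $\bE R_n\leq\frac43v$. Let $T\geq1$ be the first $i$ with $R_i>3$, or $T=n$ if there is none, and put $h_i=g_{\min(i,T)}$. Doob's inequality gives $\bP(T<n)\leq v/2$. Since $|g_n-g_T|\leq1$, we get
\begin{equation}\label{eq:corr}
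\bE[\phi_0(h_n-h_0)]=\bE(g_T-g_0)^2=v-\bE(g_n-g_T)^2\geq v/2.
\end{equation}

The non-zero increments of $g^k$ have size at least $2^{-k}$. By \eqref{eq:lazy}, it follows that $\sum_{j<T}|g^k_j-g^k_{j-1}|\leq4\cdot2^k$. The step at time $T$ has size at most $1$. Hence, for any $r\geq1$ disjoint intervals $(a_l,b_l]$,
\begin{equation}\label{eq:variation}
\sum_{l=1}^r|h_{b_l}-h_{a_l}|\leq1+2r2^{-k}+4\cdot2^k\leq11\sqrt r,
\end{equation}
where we chose $k$ with $\sqrt r<2^k\leq2\sqrt r$.

The increment $h_i-h_{i-1}$ has mean zero in $\omega_i$ when the other bits are fixed, and $\phi_i$ does not depend on $\omega_i$. So $\bE[\phi_i(h_i-h_{i-1})]=0$, and \eqref{eq:corr} becomes
\[
v/2\leq\bE\sum_{i=1}^n(\phi_0-\phi_i)(h_i-h_{i-1}).
\]
For fixed $\omega$, the set $\{i:\phi_i\neq\phi_0\}$ is a union of at most $N$ intervals, and $\phi_0-\phi_i$ is a constant sign on it. By \eqref{eq:variation} the sum is at most $11\sqrt N$.
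\end{proof}

For a sequence $\gamma=(x_0,\dots,x_n)$ in $X$ and a set $S$, the \emph{crossing number} $N_\gamma(S)$ is the number of $i$ such that $S$ splits $\{x_{i-1},x_i\}$.

\begin{prop}\label{prop:crossing}
Let $X$ be a finite metric space and $D>c_1(\Ts(X))$. There is a cut measure $w$ satisfying \eqref{eq:upper} such that, for every sequence $\gamma$ in $X$ with set of terms $A$,
\begin{equation}\label{eq:crossing}
\mst(A)\leq88\int\sqrt{N_\gamma(S)}\,dw(S).
\end{equation}
\end{prop}

\begin{proof}
Choose $f\colon\Ts(X)\to L_1$ with $\tau(u,v)\leq\|f(u)-f(v)\|_1\leq D\tau(u,v)$, and let $\lambda$ be as in \eqref{eq:cutcone}. The pairs $(\omega,x)$ and $(\omega\triangle\{x\},x)$ are at distance zero. So if $\lambda(\phi)>0$, then $\phi(\omega,x)$ does not depend on the lamp at $x$. Let $\omega$ be a uniformly random subset of $X$, and define
\[
w(\{S\})=\sum_\phi\lambda(\phi)\,\bP\big(\{x:\phi(\omega,x)=1\}=S\big).
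\]
Then $\delta_w(\{x,y\})=\bE\|f(\omega,x)-f(\omega,y)\|_1\leq Dd(x,y)$.

Deleting terms of $\gamma$ does not increase crossing numbers. So we may assume that $\gamma=(x_0,\dots,x_n)$ has distinct terms and that $n\geq1$. Let $\omega'$ be obtained from $\omega$ by resampling the lamps in $A$. Both $B=\omega\triangle\omega'$ and $A\setminus B$ are uniformly random subsets of $A$. Concatenating tours of these two sets gives
\[
\mst(A)\leq2\,\bE\tsp(x_0,B,x_0)\leq2\sum_\phi\lambda(\phi)\,\bE|\phi(\omega,x_0)-\phi(\omega',x_0)|
=4\sum_\phi\lambda(\phi)\,\bE\Var\big(\phi(\omega,x_0)\mid\omega\setminus A\big).
\]
Now fix $\omega\setminus A$ and apply Lemma~\ref{lem:boolean} to the functions $\phi_i=\phi(\omega,x_i)$ of the lamps at $x_0,\dots,x_n$. The number $N$ in the lemma is $N_\gamma(\{x:\phi(\omega,x)=1\})$, and \eqref{eq:crossing} follows.
\end{proof}

We can now prove the characterization.

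\begin{thm}\label{thm:main}
Every metric space $X$ satisfies
\[
2^{-7}\sqrt{\sigma(X)}\leq c_1(\Ts(X))\leq2\sigma(X).
\]
In particular, for a connected graph $G$, the lamplighter graph $\La(G)$ embeds bi-Lipschitzly into $L_1$ if and only if $\sigma(G)<\infty$.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:ts} and~\ref{lem:embed}, only the first inequality remains, and we may take $X$ finite. Let $D$ and $w$ be as in Proposition~\ref{prop:crossing}. Given $A$, choose an enumeration $\gamma$ of $A$ of length at most $2\mst(A)$. Then $\int N_\gamma\,dw\leq2D\mst(A)$ by \eqref{eq:upper}. Also $N_\gamma(S)=0$ unless $S$ splits $A$. By \eqref{eq:crossing} and the Cauchy--Schwarz inequality,
\[
\mst(A)^2\leq88^2\,\delta_w(A)\cdot2D\mst(A).
\]
So the measure $2^{14}Dw$ witnesses $\sigma(X)\leq2^{14}D^2$.
\end{proof}

\begin{cor}\label{cor:wreath}
Let $H$ and $\Gamma$ be finitely generated groups, with $H$ non-trivial. Then $H\wr\Gamma$ embeds bi-Lipschitzly into $L_1$ if and only if $H$ does and $\sigma(\Gamma)<\infty$.
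\end{cor}

\begin{proof}
The word distance between $(a,x)$ and $(b,y)$ is
\[
\tsp(x,\{z:a(z)\neq b(z)\},y)+\sum_zd_H(a(z),b(z)).
\]
So $H\wr\Gamma$ contains isometric copies of $H$ and $\La(\Gamma)$, which gives necessity. Conversely, the second term embeds into $L_1$ if $H$ does. The first is handled by the proof of Lemma~\ref{lem:embed}, with the restriction of $a$ to $S_x$ in place of $A\cap S_x$.
\end{proof}

\section{Applications to amenable groups, tori and diamonds}\label{sec:app}

In each application we test a cut measure on separated sets at many scales. An isoperimetric inequality then shows that a single cut is useful at only a bounded number of scales. This scheme was developed for transportation cost spaces by Gartland and Ostrovskii \cite{GO26} and by Gartland, Ostrovskii, Rabani and Young \cite{GORY26}. It was carried over to the planar lamplighter group in \cite{A+26}. Below, $\partial S$ is the edge boundary of $S$.

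\begin{thm}\label{thm:amenable}
A finitely generated amenable group $\Gamma$ has $\sigma(\Gamma)<\infty$ if and only if it is virtually cyclic. Hence, for a non-trivial finitely generated group $H$, the group $H\wr\Gamma$ embeds bi-Lipschitzly into $L_1$ if and only if $H$ does and $\Gamma$ is virtually cyclic.
\end{thm}

\begin{proof}
A virtually cyclic group embeds bi-Lipschitzly into $\bZ$, so it has finite $\sigma$. Suppose that $\Gamma$ is not virtually cyclic and that $D=\sigma(\Gamma)<\infty$. Let $q$ be the degree of the Cayley graph and $V(r)$ the cardinality of a ball of radius $r$. Then $V(r)/r\to\infty$ by \cite{WD84}.

The inequality of Coulhon and Saloff-Coste \cite{CS93} states that $|\partial S|\geq|S|/(2r)$ whenever $V(r)\geq2|S|$. Since $\Gamma$ is infinite, $V(3r+1)\geq2V(r)$. So for $r\geq1$,
\begin{equation}\label{eq:csc}
|S|\leq8r|\partial S|\qquad\text{whenever }|S|\leq V(r).
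\end{equation}
Fix $K$. Choose positive integers $r_1<\dots<r_K$ such that $V(r)/r\geq V(r_k)/r_k$ for all $r\geq r_k$, and such that both $r_k$ and $V(r_k)/r_k$ at least double at each step. We claim that every finite $S\subset\Gamma$ satisfies
\begin{equation}\label{eq:scales}
\sum_{k=1}^K\frac{\min\{V(r_k),|S|\}}{r_k}\leq48|\partial S|.
\end{equation}
The terms with $V(r_k)\geq|S|$ at least halve at each step, and each is at most $8|\partial S|$ by \eqref{eq:csc}. The other terms at least double at each step. If $r$ is the largest radius with $V(r)<|S|$, each of them is at most $V(r)/r\leq|S|/r\leq16|\partial S|$, by \eqref{eq:csc} for $r+1$. This proves \eqref{eq:scales}.

For a finite $F\subset\Gamma$, let $bF$ be the set of points of $F$ with a neighbour outside $F$. By amenability $|bF|/|F|$ can be made arbitrarily small. Passing to a component, we may take $F$ connected. Let $M\subset F$ be a maximal set with pairwise distances greater than $2\rho$, and put $Z=M\cup bF$. The balls of radius $\rho$ around the points of $M$ are disjoint, so $|M|\leq|F|/V(\rho)+|bF|$. Every point of $F$ is within $2\rho$ of $M$, and $F$ is connected, so
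\[
\mst(Z)\leq(4\rho+1)|M|+2\rho|bF|.
\]
Choosing first $\rho$ and then $F$, we can make $\mst(Z)/|F|$ and $1/|F|$ as small as we wish.

Let $w$ be a cut measure on $F$ satisfying \eqref{eq:upper} and \eqref{eq:lower}. The sets that split $Z$ have measure at most $D\mst(Z)$. Discard them, and replace each remaining set by its complement in $F$ if it contains $Z$. This gives a measure $w'$ on subsets of $F\setminus Z$. All boundary edges of such a set in $\Gamma$ lie inside $F$, so $\int|\partial S|\,dw'\leq Dq|F|$.

Give the elements of $\Gamma$ independent uniform labels in $[0,1]$. Let $A_k$ be the set of $x\in F$ whose label is the least in the ball of radius $r_k$ around $x$. Each $x\in F$ lies in $A_k$ with probability $1/V(r_k)$, and distinct points of $A_k$ are more than $r_k$ apart. By \eqref{eq:lower},
\[
r_k\Big(\frac{|F|}{V(r_k)}-1\Big)\leq\bE\mst(A_k)\leq D\mst(Z)+\int\min\Big\{1,\frac{|S|}{V(r_k)}\Big\}\,dw'(S).
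\]
Multiply by $V(r_k)/(r_k|F|)$, sum over $k$, and use \eqref{eq:scales}. Letting $\mst(Z)/|F|$ and $1/|F|$ tend to zero, we obtain $K\leq48Dq$. Since $K$ was arbitrary, this is a contradiction. The last assertion follows from Corollary~\ref{cor:wreath}.
\end{proof}

For sharp bounds we use Proposition~\ref{prop:crossing} directly, which avoids the square root in Theorem~\ref{thm:main}. The analogue of the next result for transportation cost spaces is the main theorem of \cite{GORY26}.

\begin{thm}\label{thm:tori}
For all $m,n\geq2$ we have $m\log n\lesssim c_1(\bZ_2\wr\bZ_n^m)\lesssim m\log n$.
\end{thm}

\begin{proof}
The upper bound is \cite[Corollary 8]{BMSZ22}, and the case $m=2$ is proved in \cite{A+26}. Let $m\geq3$ and $D>c_1(\Ts(\bZ_n^m))$, and take $w$ from Proposition~\ref{prop:crossing}. By Lemma~\ref{lem:ts} it suffices to show that $D\gtrsim m\log n$. Taking complements, we may assume that $w$ lives on non-empty sets with $|S|\leq n^m/2$. By \eqref{eq:upper}, $\int|\partial S|\,dw\leq Dmn^m$.

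For such a set write $|S|=a^m$ and $a=ne^{-t}$, so that $tm\geq\ln2$. Bollob\'as and Leader \cite{BL91} proved, already for the edges of the grid, that
\[
|\partial S|\geq\min_{1\leq r\leq m}r|S|^{1-1/r}n^{m/r-1}=\frac{|S|}n\min_{1\leq r\leq m}re^{tm/r}.
\]
The last minimum is $me^t$ if $t\geq1$, and it is always at least $etm$. Therefore
\begin{equation}\label{eq:bl}
|\partial S|\geq\min\{t,1\}\,ma^{m-1}.
\end{equation}

Let $\ell$ range over the $\lfloor\log_2n\rfloor$ numbers $2^{k+1/2}$ with $k\geq0$ an integer and $\ell\leq n/\sqrt2$. Put $\rho=m\ell/200$. A ball of radius $\rho$ has cardinality at most
\[
e^{8\rho/\ell}\Big(\sum_{j\in\bZ}e^{-8|j|/\ell}\Big)^m\leq\big(e^{1/25}(1+\ell/4)\big)^m\leq\ell^m.
\]
So there is a set of at least $(n/\ell)^m\geq2$ points with pairwise distances greater than $\rho$. Translating and thinning it at random, we get a random set $A_\ell$ with the same separation that contains each point with probability $\ell^{-m}$. Then $\bE\mst(A_\ell)\geq\frac12\rho(n/\ell)^m$.

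Any enumeration $\gamma$ of $A_\ell$ has $N_\gamma(S)\leq2|S\cap A_\ell|$. Moreover
\[
\bE\sqrt{|S\cap A_\ell|}\leq\min\{(a/\ell)^m,(a/\ell)^{m/2}\}.
\]
Take expectations in \eqref{eq:crossing}, multiply by $m\ell^{m-1}$, and sum over $\ell$. This gives
\[
m^2n^m\log n\lesssim\int ma^{m-1}\sum_\ell\min\Big\{\frac a\ell,\Big(\frac\ell a\Big)^{m/2-1}\Big\}\,dw(S).
\]
Since $m\geq3$, the sum over $\ell$ is $O(1)$. If $t<\frac14\ln2$, then $\ell/a<2^{-1/4}$ for all $\ell$, and the sum is $O(2^{-m/8})=O(1/m)$. In either case the integrand is $O(|\partial S|)$ by \eqref{eq:bl}. Hence $m^2n^m\log n\lesssim Dmn^m$.
\end{proof}

The diamond graph $D_0$ is a single edge, and $D_{k+1}$ is obtained from $D_k$ by replacing each edge with two parallel paths of length $2$. The bound $c_1(\La(D_k))=O(k)$ from \cite[Section 4]{BMSZ22} is also optimal.

\begin{cor}
$c_1(\La(D_k))\gtrsim k$.
\end{cor}

\begin{proof}
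Take $D$ and $w$ as in Proposition~\ref{prop:crossing}. For $1\leq j\leq k$, view the vertices of $D_j$ as a subset $A_j$ of $D_k$, and let $\gamma_j$ be an Euler tour of $D_j$. Then $\mst(A_j)\geq\frac12\,2^{k-j}4^j$. Each edge of $D_j$ has become a copy of $D_{k-j}$, which contains $2^{k-j}$ edge-disjoint paths between its two ends. So the integer $N_{\gamma_j}(S)$ is at most $|\partial S|/2^{k-j}$, and
\[
\sum_j2^{k-j}\sqrt{N_{\gamma_j}(S)}\leq\sum_{i\geq0:\ 2^i\leq|\partial S|}\sqrt{2^i|\partial S|}\leq4|\partial S|.
\]
Now \eqref{eq:crossing} and \eqref{eq:upper} give $k4^k\lesssim D4^k$, and Lemma~\ref{lem:ts} completes the proof.
\end{proof}

\section{Embeddings of lamplighter graphs without random trees}\label{sec:example}

The Lipschitz free space $\LF(X)$ of a finite metric space is the space of functions $\mu\colon X\to\mathbb R$ with sum zero, under the transportation cost norm. For infinite $X$ one completes the space of finitely supported such functions. Let $d_1(\LF(X))$ be the infimal distortion of a linear embedding into $L_1$. If $X$ stochastically $D$-embeds into tree-metrics then $d_1(\LF(X))\leq D$ \cite[Corollary 19]{BMSZ22}. Our aim is to make $d_1(\LF(X))$ large while keeping $\sigma(X)$ bounded.

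Random trees require partitions into cells of small diameter. Condition \eqref{eq:lower} asks for less, namely that each \emph{given} separated set be broken into many cells. A separated set has bounded size, so it cannot detect the cycles of a cover of very large girth. We therefore use a tower of covers, each of which breaks up the separated sets of the previous one. The cuts come from $\bZ_2$-homology covers, which were used to embed graphs of large girth by Arzhantseva, Guentner and \v Spakula \cite{AGS12} and by Ostrovskii \cite{Ost12}.

Call a finite connected graph $Y$ \emph{cubical} if it comes with an injection $c$ of its vertices into some $\bF_2^E$ under which adjacent vertices differ in exactly one coordinate. Let $\rho_Y(x,y)$ be the Hamming distance between $c(x)$ and $c(y)$. For an integer $h\geq1$ define a random partition $\cP(Y,h)$ as follows. Select each coordinate independently with probability $1/h$, and put two vertices in the same cell if they agree on all selected coordinates.

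\begin{lem}\label{lem:cover}
Let $Y$ be cubical and let $h,M\geq1$ be integers. There are a cubical graph $Y'$ and a covering map $\pi\colon Y'\to Y$ with the following properties.
\begin{enumerate}
\item[(a)] $\rho_Y(\pi x,\pi y)\leq\rho_{Y'}(x,y)$ for all $x,y\in Y'$.
\item[(b)] Suppose that $B\subset Y'$, $1\leq|B|\leq M$, and $\rho_{Y'}(x,y)\geq h$ for distinct $x,y\in B$. Then the expected number of cells of $\cP(Y',h)$ that meet $B$ is at least $1+\frac14(|B|-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $L$ with $Me^{-L/h}\leq\frac1{10}$. Free groups are residually finite, so $Y$ has a finite connected cover $Z$ of girth greater than $ML$. Fix a vertex $z_0$ of $Z$. The vertices of $Y'$ are the chains $x\in\bF_2^{E(Z)}$ whose boundary is $z_0+z$ for some vertex $z=p(x)$. Join $x$ to $x+e$ for each edge $e$ at $p(x)$. Every such chain comes from a walk starting at $z_0$, so $Y'$ is connected. It is cubical through its inclusion in $\bF_2^{E(Z)}$, and $p$ is a covering map. Let $\pi$ be $p$ followed by the covering $Z\to Y$.

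The chain $x+y$ has boundary $p(x)+p(y)$, and each edge of $Z$ changes one coordinate of $c$. So $c(\pi x)+c(\pi y)$ is a sum of $\rho_{Y'}(x,y)$ unit vectors. This proves (a).

For (b), join two points of $B$ when $\rho_{Y'}\leq L$, and let $K$ be a component of the resulting graph. Take the union of the chains $x+y$ over the edges of a spanning tree of $K$. It has fewer than $ML$ edges, so it is a forest $F\subset Z$. For any $x,y\in K$ the chain $x+y$ is supported in $F$, and hence it is the path in $F$ from $p(x)$ to $p(y)$.

Fix $o\in K$ and list $K$ in order of distance from $o$. For $x\neq o$ let $I_x$ consist of the last $\lceil h/2\rceil$ edges of the path from $p(o)$ to $p(x)$. Let $y\in K$ precede $x$. If the path from $p(o)$ to $p(y)$ met $I_x$, it would contain the first edge of $I_x$. Both $p(x)$ and $p(y)$ would then be within $\lceil h/2\rceil-1$ of the far end of that edge, giving $\rho_{Y'}(x,y)<h$. So $x$ and $y$ differ on every coordinate of $I_x$.

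Some coordinate of $I_x$ is selected with probability at least $1-e^{-1/2}>0.39$. The probability that a given point of $K$ shares its cell with a point of $B\setminus K$ is at most $Me^{-L/h}\leq0.1$. List the components one after another. Then every point of $B$ is separated from all its predecessors with probability at least $\frac14$, and (b) follows.
\end{proof}

\begin{prop}\label{prop:tower}
For every $k\geq1$ there is a finite metric space $X$ with $\sigma(X)\leq108$ and $d_1(\LF(X))\gtrsim2^k$.
\end{prop}

\begin{proof}
Put $n=4^k$, and $h_j=4^{k-j}$ for $0\leq j\leq k$. Let $Y_0$ be the cube $\{0,1\}^n$. Let $Y_{j+1}$ be the cover of $Y_j$ given by Lemma~\ref{lem:cover} with $h=h_{j+1}$ and $M=|Y_j|$. Let $X$ be the vertex set of $Y_k$. Write $\rho_j$ and $\cP_j$ for the pull-backs to $X$ of $\rho_{Y_j}$ and $\cP(Y_j,h_j)$. Then $\rho_0\leq\dots\leq\rho_k$, and $\cP_k$ is the partition into singletons. Define a metric by
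\[
d(x,y)=\sum_{j=0}^k2^{k-j}\,\bP(\cP_j\text{ separates }x\text{ and }y).
\]
The $j$th probability is at most $\min\{1,\rho_j(x,y)/h_j\}$. So the diameter of $X$ is at most $2^{k+1}$, and
\begin{equation}\label{eq:near}
\rho_j(x,y)<h_j\quad\Longrightarrow\quad d(x,y)\leq\sum_{i\leq j}2^{k-i}4^{i-j}+\sum_{i>j}2^{k-i}\leq3\cdot2^{k-j}.
\end{equation}

\emph{The Steiner distortion.} Let $w(\{S\})=\sum_j2^{k-j}\bP(S\text{ is a cell of }\cP_j)$. Then $\delta_w(\{x,y\})=2d(x,y)$. Fix a non-empty $A\subset X$, and let $\kappa_j$ be the expected number of cells of $\cP_j$ that meet $A$. Then
\[
\delta_w(A)\geq\sum_j2^{k-j}(\kappa_j-1).
\]
Choose $A_0\subset A_1\subset\dots\subset A_k=A$, where $A_j$ is a maximal subset of $A$ whose distinct points satisfy $\rho_j\geq h_j$. These sets can be nested because $\rho_j$ increases and $h_j$ decreases. Connect $A_0$ by any tree, and attach each point of $A_j\setminus A_{j-1}$ to $A_{j-1}$ using \eqref{eq:near}. This gives
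\[
\mst(A)\leq6\sum_{j=0}^k2^{k-j}(|A_j|-1).
\]
For $j<k$ the set $A_j$ projects injectively to $Y_j$, so $|A_j|\leq|Y_j|$. Its distinct points also satisfy $\rho_{j+1}\geq h_{j+1}$. By Lemma~\ref{lem:cover}(b), $|A_j|-1\leq4(\kappa_{j+1}-1)$. Finally $|A_k|=\kappa_k$. Hence $\mst(A)\leq54\,\delta_w(A)$, and $\sigma(X)\leq108$.

\emph{The free space.} Let $\pi\colon Y_k\to Y_0$ be the covering map, and give $Y_0$ the Hamming metric. For $\mu\in\LF(Y_0)$, define $\tilde\mu\in\LF(X)$ by spreading each mass $\mu(y)$ uniformly over the fibre $\pi^{-1}(y)$. An edge of $Y_k$ has $\rho_j=1$ for every $j$, so its $d$-length is at most $\sum_j2^{j-k}\leq2$. Each edge of $Y_0$ lifts to a perfect matching between two fibres. Hence $\|\tilde\mu\|\leq2\|\mu\|$. On the other hand, since $\rho_0\leq n$,
\[
d\geq2^k(1-e^{-\rho_0/n})\geq2^{-k-1}\rho_0.
\]
So $\pi$ is $2^{k+1}$-Lipschitz, and $\|\mu\|\leq2^{k+1}\|\tilde\mu\|$. Khot and Naor \cite{KN06} proved that $d_1(\LF(\{0,1\}^n))\gtrsim n$. Therefore $d_1(\LF(X))\gtrsim2^{-k}n=2^k$.
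\end{proof}

\begin{thm}\label{thm:example}
There is a connected graph $G$ of maximal degree $3$ such that $\La(G)$ embeds bi-Lipschitzly into $L_1$, but $\LF(G)$ is not isomorphic to a subspace of $L_1$. In particular, there is no $D$ for which all finite subsets of $G$ stochastically $D$-embed into tree-metrics.
\end{thm}

\begin{proof}
Let $X$ be the space from Proposition~\ref{prop:tower} and $q=|X|$. Rescale so that distinct points are at distance at least $q$. Replace each $x\in X$ by a path $P_x$ with vertices $v_{xy}$, $y\neq x$. Join $v_{xy}$ to $v_{yx}$ by a new path with $\ell_{xy}=\lceil d(x,y)\rceil$ edges. The resulting graph $G_k$ has maximal degree $3$. If $v_x$ is a fixed vertex of $P_x$, then
\[
d(x,y)\leq d_{G_k}(v_x,v_y)\leq3d(x,y).
\]
So $d_1(\LF(G_k))\gtrsim2^k$.

Delete one uniformly random edge from each of the new paths. What remains is a family of trees $T_x\supset P_x$. Attach each $T_x$, at $v_x$, to the point $x$ of the space $(X,3d)$. The natural map from $G_k$ into this glued space is non-contracting. An edge of the path from $v_{xy}$ to $v_{yx}$ is deleted with probability $1/\ell_{xy}$, and its ends are then at distance at most $6\ell_{xy}$. So this map is a stochastic $7$-embedding. By Lemma~\ref{lem:permanence}, with $(X,3d)$ and the individual tree edges as pieces, $\sigma(G_k)\leq14\cdot108$.

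Obtain $G$ by joining $G_k$ to $G_{k+1}$ with a single edge for every $k$, using distinct vertices of degree $2$. Then $\sigma(G)<\infty$ by Lemma~\ref{lem:permanence}(b), so $\La(G)$ embeds into $L_1$ by Theorem~\ref{thm:main}. Each $G_k$ is an isometric subset of $G$, so $d_1(\LF(G))=\infty$.
\end{proof}

\section{A remark on Lipschitz free spaces}\label{sec:free}

Theorem~\ref{thm:example} shows that an embedding of the lamplighter space does not yield one of the free space. The opposite implication holds, because the crossing inequality also follows from a linear embedding of $\LF(X)$. For $\mu\in\LF(X)$ write $\mu(S)=\sum_{x\in S}\mu(x)$.

\begin{prop}\label{prop:free}
If $X$ is finite and $D>d_1(\LF(X))$, then the conclusion of Proposition~\ref{prop:crossing} holds, with the constant $2$ in place of $88$.
\end{prop}

\begin{proof}
Let $T\colon\LF(X)\to L_1$ be linear with $\|\mu\|\leq\|T\mu\|_1\leq D\|\mu\|$. Fix $o\in X$ and put $u_t(x)=T(\1_{\{x\}}-\1_{\{o\}})(t)$. Let $w$ be the image of the measure $dt\,ds$ under $(t,s)\mapsto\{x:u_t(x)>s\}$, restricted to proper non-empty subsets. Then $\delta_w(\{x,y\})=\|T(\1_{\{x\}}-\1_{\{y\}})\|_1$, which gives \eqref{eq:upper}. Since $T\mu(t)=\int\mu(\{u_t>s\})\,ds$, we also have
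\[
\|\mu\|\leq\int|\mu(S)|\,dw(S).
\]

Given $\gamma=(x_0,\dots,x_n)$ with set of terms $A$, let $\mu=\sum_i\varepsilon_i(\1_{\{x_i\}}-\1_{\{x_{i-1}\}})$, with independent uniform signs $\varepsilon_i$. Then $\bE|\mu(S)|\leq\sqrt{N_\gamma(S)}$. It remains to prove that $\mst(A)\leq2\bE\|\mu\|$.

Let $\mathcal C_r$ be the set of components of the graph on $A$ that joins points at distance at most $r$, and let $C_r(x)$ be the component of $x$. Kruskal's algorithm gives $\mst(A)=\int_0^\infty(|\mathcal C_r|-1)\,dr$. With the convention $\sign0=0$, the function $x\mapsto\int_0^\infty\sign\mu(C_r(x))\,dr$ is $2$-Lipschitz on $A$. Extending it to $X$ and pairing it with $\mu$ yields
\[
2\|\mu\|\geq\int_0^\infty\sum_{C\in\mathcal C_r}|\mu(C)|\,dr.
\]
If $C\neq A$, then $\mu(C)$ is a non-empty sum of independent signs, so $\bE|\mu(C)|\geq1$. Taking expectations finishes the proof.
\end{proof}

The Cauchy--Schwarz step in the proof of Theorem~\ref{thm:main} now gives $\sigma(X)\leq8\,d_1(\LF(X))^2$. Combining this with Lemma~\ref{lem:embed} and Theorem~\ref{thm:amenable}, we obtain the following.

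\begin{cor}\label{cor:free}
Every metric space $X$ satisfies $c_1(\Ts(X))\leq16\,d_1(\LF(X))^2$. The free space of a finitely generated amenable group is isomorphic to a subspace of $L_1$ if and only if the group is virtually cyclic.
\end{cor}

Thus a stochastic embedding of a graph into trees gives an embedding of its free space into $L_1$, which in turn gives an embedding of its lamplighter graph. The three properties are equivalent for Cayley graphs of amenable groups, while in general the second implication cannot be reversed. Our arguments do not decide whether the first can be reversed, nor whether the square root in Theorem~\ref{thm:main} is necessary.

\begin{thebibliography}{BMSZ22}

\bibitem[A+26]{A+26} G. Antonelli, E. Caputo, N. Cavallucci, L. Nalon, A. Naor and P. Wald, \emph{Planar lamplighter is not of negative type}, arXiv:2608.16706.

\bibitem[AG\v S12]{AGS12} G. Arzhantseva, E. Guentner and J. \v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012).

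\bibitem[BMSZ21]{BMSZ21} F. Baudier, P. Motakis, Th. Schlumprecht and A. Zs\'ak, \emph{On the bi-Lipschitz geometry of lamplighter graphs}, Discrete Comput. Geom. 66 (2021).

\bibitem[BMSZ22]{BMSZ22} F. Baudier, P. Motakis, Th. Schlumprecht and A. Zs\'ak, \emph{Stochastic approximation of lamplighter metrics}, Bull. Lond. Math. Soc. 54 (2022); arXiv:2003.06093.

\bibitem[BL91]{BL91} B. Bollob\'as and I. Leader, \emph{Edge-isoperimetric inequalities in the grid}, Combinatorica 11 (1991).

\bibitem[BT14]{BT14} D. Bryant and P. F. Tupper, \emph{Diversities and the geometry of hypergraphs}, Discrete Math. Theor. Comput. Sci. 16 (2014); arXiv:1312.5408.

\bibitem[CSV12]{CSV12} Y. de Cornulier, Y. Stalder and A. Valette, \emph{Proper actions of wreath products and generalizations}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem[CS93]{CS93} T. Coulhon and L. Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana 9 (1993).

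\bibitem[Gar25]{Gar25} C. Gartland, \emph{Hyperbolic metric spaces and stochastic embeddings}, arXiv:2406.10986.

\bibitem[GO26]{GO26} C. Gartland and M. Ostrovskii, \emph{Lower estimates for $L_1$-distortion of transportation cost spaces}, arXiv:2602.14852.

\bibitem[GORY26]{GORY26} C. Gartland, M. Ostrovskii, Y. Rabani and R. Young, \emph{$L_1$-distortion of earth mover distances and transportation cost spaces on high dimensional grids}, arXiv:2602.19434.

\bibitem[GRR26]{GRR26} C. Gartland, B. Randrianantoanina and N. L. Randrianarivony, \emph{Nonlinear type and metric embeddings of lamplighter spaces}, arXiv:2603.29011.

\bibitem[KN06]{KN06} S. Khot and A. Naor, \emph{Nonembeddability theorems via Fourier analysis}, Math. Ann. 334 (2006).

\bibitem[L\'ep76]{Lep76} D. L\'epingle, \emph{La variation d'ordre $p$ des semi-martingales}, Z. Wahrsch. Verw. Gebiete 36 (1976).

\bibitem[NP08]{NP08} A. Naor and Y. Peres, \emph{Embeddings of discrete groups and the speed of random walks}, Int. Math. Res. Not. (2008).

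\bibitem[NP11]{NP11} A. Naor and Y. Peres, \emph{$L_p$ compression, traveling salesmen, and stable walks}, Duke Math. J. 157 (2011).

\bibitem[Ost12]{Ost12} M. Ostrovskii, \emph{Low-distortion embeddings of graphs with large girth}, J. Funct. Anal. 262 (2012).

\bibitem[Ost13]{Ost13} M. Ostrovskii, \emph{Metric embeddings}, De Gruyter Studies in Mathematics 49, 2013.

\bibitem[PX88]{PX88} G. Pisier and Q. Xu, \emph{The strong $p$-variation of martingales and orthogonal series}, Probab. Theory Related Fields 77 (1988).

\bibitem[Tal93]{Tal93} M. Talagrand, \emph{Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem}, Geom. Funct. Anal. 3 (1993).

\bibitem[WD84]{WD84} A. J. Wilkie and L. van den Dries, \emph{An effective bound for groups of linear growth}, Arch. Math. 42 (1984).

\end{thebibliography}

\end{document}
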